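\documentclass[twocolumn,a4paper]{article}
\usepackage[margin=1.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,graphicx}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\MCO}[3]{[#1]^{#2}_{#3}}
\newcommand{\sqO}[2]{[#1]_{#2}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Fix}{\mathsf{Fix}}
\newcommand{\Mon}{\mathsf{Mon}}
\newcommand{\Real}{\mathsf{Real}}
\newcommand{\Flip}{\mathsf{Flip}}
\newcommand{\Mod}{\mathsf{Mod}}
\newcommand{\Cliff}{\mathsf{Cliff}}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\begin{document}

\title{One Axis is Enough: Hermitian Gates and the Six Ways to Fail Universality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Two fixed axes of $\pi$ rotation are known to complete the CNOT to a universal Hermitian gate set. Here we show that one axis suffices, and we find every axis which does. The CNOT and the $\pi$ rotation about $\hat v$ approximate all unitaries on two or more qubits, with no ancilla, if and only if $v_xv_yv_z\neq0$. For an explicit axis, one reusable ancilla gives the Clifford+T gates exactly. Moreover, we settle the underlying question for arbitrary qubit gates. A gate set is universal on sufficiently many qubits unless, after the same change of basis on every qubit, all of its gates lie in one of six classes: gates with the all-zero state as an eigenvector, monomial gates, real gates, gates which commute with the spin flip, gates which shift the Hamming weight by a constant modulo a given prime, and Clifford gates. No class can be omitted. This is a quantum counterpart of Post's completeness theorem. We apply it to find a single Hermitian two-qubit gate which is universal on its own.
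\end{abstract}

\section{Introduction}

Every gate which a quantum computer offers has to be calibrated, so it is useful to know how small a universal gate set can be. Hermitian gates are attractive for this purpose, since each is its own inverse and the single-qubit ones are $\pi$ pulses. Zindorf and Bose \cite{ZB} showed that the set $\{CNOT,H,\Pi_T\}$, which holds $\pi$ rotations about two fixed axes, is universal. This raises two questions. Is the second axis needed? And what exactly can prevent a set of gates from being universal? We answer both.

Firstly, a single $\pi$ rotation generates a group of order two, so it falls outside the standard criteria. Shi \cite{Shi} proved that the CNOT and a real single-qubit gate generate a dense set of real gates if the \emph{square} of that gate does not preserve the computational basis, which excludes Hermitian gates. One can apply his theorem to the product of $X$ and a real $\pi$ rotation, taking $X$ from an ancilla in the state $\ket1$. This gives a one-axis set, but only for computation encoded in real amplitudes. More recently, Koh et al.\ \cite[Theorem 18]{Koh} determined which single-qubit gates complete $\{X,S,CNOT\}$. We determine which sets of single-qubit gates complete the CNOT alone.

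Secondly, Post \cite{Post} listed all the ways in which Boolean gates can fail to be universal. The quantum version of this problem was raised by Aaronson, Grier and Schaeffer \cite{AGS}, and Aaronson \cite{Aar} asked specifically for a theorem stating that every qubit gate set is either universal or fails in one of a list of prescribed ways. Answers are known for sets which contain all single-qubit gates \cite{Bry} or all Clifford gates \cite{NRS}, for subsets of the Clifford gates \cite{GS}, and for two-qubit Hamiltonians acting on two qubits \cite{CLMO}. Ivanyos \cite{Iva} showed that universality is decidable, and Karamchedu, Fox and Gottesman \cite{KFG} lowered the number of qubits on which it has to be tested. These two works provide a test rather than a list. Liu and Meng \cite{LM} recently gave a dichotomy for a different problem, the exact evaluation of circuit amplitudes. To our knowledge, a complete list of obstructions to universality has not been given, even for one- and two-qubit gates.

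Our results appear in the following order. We first define six classes of gates which are not universal. We then characterize the single-qubit gates which are universal with the CNOT (Theorem~\ref{thm:cnot}). This reduces the two axes of \cite{ZB} to \emph{one}, and shows that any axis off the three coordinate planes will do. Next we prove our main result, that the six classes are the \emph{only} obstructions for arbitrary gates on any number of qubits (Theorem~\ref{thm:main}). Its proof starts from the method of \cite{Iva}, and so relies on a theorem of Guralnick and Tiep \cite{GT} which uses the classification of finite simple groups. Theorem~\ref{thm:cnot} is independent of that theorem. Finally, we reduce the three Hermitian gates of \cite{ZB} to a \emph{single} one (Theorem~\ref{thm:single}).

\section{Gate sets}

Following \cite{ZB}, we write $\Pi(\hat v)=v_xX+v_yY+v_zZ$ for the Hermitian $\pi$-rotation about a unit vector $\hat v$, $\sqO{U}{t}$ for a gate on qubit $t$, and $\MCO{U}{c}{t}$ for the same gate controlled by $c$. We use $P(\psi)=\mathrm{diag}(1,e^{i\psi})$ for the phase gate, $\bar U$ for the complex conjugate, and $\propto$ for equality up to a global phase.

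A gate set $\Gamma$ is any collection of unitaries, each acting on a finite number of qubits. Let $G_n$ be the closure of the group generated by the global phases and by the gates of $\Gamma$, applied to any ordered choice of distinct qubits out of $n$. By compactness, it makes no difference whether inverses are supplied. As in \cite{Iva}, we call $\Gamma$ \emph{$n$-universal} if $G_n=U(2^n)$, and \emph{universal} if this holds for some $n\ge2$. It then holds for every larger $n$, since two-qubit gates generate all unitaries \cite{Bar}. No qubit is assumed to start in a known state.

A change of \emph{frame} replaces each $k$-qubit gate $U\in\Gamma$ by $w^{\otimes k}U(w^\dagger)^{\otimes k}$, with one fixed $w\in U(2)$. It rotates all Bloch spheres together and does not affect $n$-universality. The classes which we need are defined in Table~\ref{tab:classes}. The gates of $\Mod_p$ shift the Hamming weight of all basis states by the same amount modulo $p$. The class $\Flip$ is the same in every frame, and it contains all single-qubit gates.

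\begin{table}[h]
\centering
\resizebox{0.99\linewidth}{!}{
\begin{tabular}{|c||l|}
\hline
Class & Condition on a $k$-qubit gate $U$\\
\hline
$\Fix$ & $U\ket0^{\otimes k}\propto\ket0^{\otimes k}$\\
$\Mon$ & one nonzero entry in each column\\
$\Real$ & $\bar U\propto U$\\
$\Flip$ & $Y^{\otimes k}\bar UY^{\otimes k}\propto U$\\
$\Mod_p$ & $UP(\frac{2\pi}{p})^{\otimes k}U^\dagger\propto P(\frac{2\pi}{p})^{\otimes k}$\\
$\Cliff$ & maps Pauli strings to $\pm$ Pauli strings\\
\hline
\end{tabular}}
\caption{The six classes. There is one class $\Mod_p$ for each prime $p$.}
\label{tab:classes}
\end{table}

\begin{lemma}\label{lem:nec}
If, in some frame, all gates of $\Gamma$ lie in one class of Table~\ref{tab:classes}, then $\Gamma$ is not universal.
\end{lemma}
\begin{proof}
The $n$-qubit gates of a class form a closed group which contains the phases and the qubit permutations, and $U\otimes I$ is in the class whenever $U$ is. This group therefore contains $G_n$. It is a proper subgroup of $U(2^n)$ for $n\ge2$, since $\Flip$ does not contain the CZ gate and the other classes do not contain a generic single-qubit gate.
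\end{proof}

\section{One fixed axis}\label{sec:axis}

In this section $\Gamma=\{CNOT\}\cup\Gamma_1$, where $\Gamma_1$ holds single-qubit gates. Let $K\subseteq SO(3)$ be the group generated by their Bloch rotations. We say that $K$ \emph{preserves an axis} if it maps that line to itself, possibly reversing it. We call $\Gamma_1$ \emph{admissible} if it contains a non-Clifford gate and $K$ preserves none of the $x$, $y$ and $z$ axes.

The useful property of the CNOT is that it is a Householder reflection $I-2\ket r\bra r$. We call $\ket r$ the \emph{root} of such a reflection. The two CNOT gates and the SWAP all lie in $G_2$, and their roots are
\[
\ket{r_1}=\ket{1,-},\quad \ket{r_2}=\ket{-,1},\quad \ket{r_3}=\ket{r_1}-\ket{r_2},
\]
the last being the singlet. If $u$ is a product of gates from $\Gamma_1$ and their inverses, with Bloch rotation $g$, then $\ket r=(u\ket1)\ket-$ is the root of another reflection in $G_2$. Setting $c=\hat x\cdot g\hat z$, the Bloch vectors give
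\begin{equation}\label{eq:overlap}
|\langle r|r_2\rangle|^2=\frac{1+c}{4},\qquad |\langle r|r_3\rangle|^2=\frac{1-c}{4}.
\end{equation}
These two overlaps provide an irrational angle, which we detect through algebraic integers as in \cite{BMPRV,Shi}.

\begin{lemma}\label{lem:infinite}
If $\Gamma_1$ is admissible, then $u$ can be chosen with $c\notin\{0,\pm1\}$, and $G_2\cap SU(4)$ is infinite.
\end{lemma}
\begin{proof}
Suppose that $\hat x\cdot g\hat z\in\{0,\pm1\}$ for all $g\in K$. Then every line in the orbit of the $x$ axis is equal or perpendicular to every line in the orbit of the $z$ axis. If the orbits are disjoint, they span orthogonal subspaces of $\mathbb R^3$. One of these is a line, so $K$ preserves the $x$ or the $z$ axis. Otherwise the orbits coincide and consist of mutually perpendicular lines, two of which are the $x$ and $z$ axes. Then $K$ permutes the coordinate axes, and $\Gamma_1$ is Clifford. Both cases are excluded, so we can take $c\notin\{0,\pm1\}$.

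The product of two reflections whose roots have squared overlap $\cos^2\theta$ has eigenvalues $1,1,e^{\pm2i\theta}$. If it has finite order, then $4\cos^2\theta=2+e^{2i\theta}+e^{-2i\theta}$ is an algebraic integer whose conjugates lie in $[0,4]$. If this held for both pairs in \eqref{eq:overlap}, then $c$ would be a nonzero algebraic integer with all conjugates in $[-1,1]$. The product of these conjugates is a nonzero integer, which forces $c=\pm1$. One of the two products therefore has infinite order.
\end{proof}

The next lemma, which we prove in Appendix~\ref{apx:two}, rules out the structures which an infinite proper subgroup could preserve.

\begin{lemma}\label{lem:primitive}
If $\Gamma_1$ is admissible, then
(a) $G_2$ is irreducible on $\mathbb C^4$;
(b) it preserves no nonzero bilinear form up to scalars;
(c) it does not permute two orthogonal planes; and
(d) it does not permute four orthogonal lines.
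\end{lemma}

Combining the two lemmas gives the following theorem.

\begin{theorem}\label{thm:cnot}
If $\Gamma_1$ is admissible, then $\{CNOT\}\cup\Gamma_1$ is $n$-universal for every $n\ge2$. Otherwise it is not universal.
\end{theorem}
\begin{proof}
If $K$ preserves the $z$ axis, then $\Gamma\subseteq\Mon$. If it preserves the $x$ axis, the same holds in the Hadamard frame, in which the CNOT is only reversed. A single-qubit gate satisfies $\bar u\propto YuY$, so it preserves the $y$ axis iff it is in $\Real$. The remaining inadmissible sets are in $\Cliff$. In each case Lemma~\ref{lem:nec} applies.

Now let $\Gamma_1$ be admissible, and let $G^0$ be the identity component of $G_2\cap SU(4)$. It is normal in $G_2$, and it is nontrivial by Lemma~\ref{lem:infinite}. The group $G_2$ permutes the isotypic components of $G^0$, transitively by Lemma~\ref{lem:primitive}(a), and by (c) and (d) there is only one. Thus $\mathbb C^4$ is a sum of copies of one irreducible representation of $G^0$, of dimension $1$, $2$ or $4$.

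In dimension $1$, the connected group $G^0\subseteq SU(4)$ would be scalar and hence trivial. In dimension $2$, we have $G^0=SU(2)\otimes I$ in a suitable basis. Its normalizer consists of tensor products, which preserve the form $Y\otimes Y$ up to scalars, contrary to (b). In dimension $4$, the group $G^0$ has a finite center and is semisimple. The compact semisimple Lie algebras with a faithful irreducible representation of this dimension are $\mathfrak{su}(2)$, $\mathfrak{su}(2)\oplus\mathfrak{su}(2)$, $\mathfrak{sp}(2)$ and $\mathfrak{su}(4)$. Each of the first three preserves a bilinear form which is unique up to a scalar, so its normalizer preserves that form up to scalars, again contrary to (b). Therefore $G^0=SU(4)$ and $G_2=U(4)$.
\end{proof}

\begin{corollary}\label{cor:axis}
The Hermitian set $\{CNOT,\Pi(\hat v)\}$ is universal iff $v_xv_yv_z\neq0$, and in that case it is $n$-universal for every $n\ge2$.
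\end{corollary}
\begin{proof}
A $\pi$-rotation preserves an axis iff $\hat v$ is parallel or perpendicular to it. Hence some coordinate axis is preserved iff some coordinate of $\hat v$ vanishes. The axis of a Clifford $\pi$-rotation is a coordinate axis or the bisector of two of them, and so it also has a vanishing coordinate.
\end{proof}

For example, one can take $\hat v=(1,1,1)/\sqrt3$. The number of axes is optimal, since the CNOT alone is monomial. As three CNOT gates give a SWAP, it is enough to have the $\pi$ pulse on one qubit and the CNOT, in both directions, between the neighbors of a chain.

The two-axis set of \cite{ZB} also reproduces the Clifford+T gates exactly. One axis retains this ability if one ancilla in the state $\ket1$ is available. Let
\[
\hat v_\star=\tfrac1{\sqrt2}\left(1,\sin\tfrac\pi8,\cos\tfrac\pi8\right),\quad
W=\sin\tfrac\pi8\,Y+\cos\tfrac\pi8\,Z,
\]
so that $\Pi_\star:=\Pi(\hat v_\star)=(X+W)/\sqrt2$.

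\begin{lemma}\label{lem:exact}
Each Clifford+T gate can be implemented exactly, up to a global phase, by a constant number of $CNOT$ and $\Pi_\star$ gates, using one ancilla $a$ which starts and ends in the state $\ket1$.
\end{lemma}
\begin{proof}
Since $X$ and $W$ anticommute, $\Pi_\star X\Pi_\star=W$ and $(XW)^2=-I$. In addition, $ZW=R_{\hat x}(\frac\pi4)$ and $(WZ)^4=iX$. Checking the two basis states of the control gives
\begin{align*}
\MCO{W}{c}{t}&=\sqO{\Pi_\star}{t}\MCO{X}{c}{t}\sqO{\Pi_\star}{t},\\
\sqO{Z}{c}&=\left(\MCO{X}{c}{t}\MCO{W}{c}{t}\right)^2,\\
\sqO{S}{c}&=\MCO{X}{c}{t}\left(\MCO{W}{c}{t}\sqO{Z}{t}\right)^4,
\end{align*}
where the first line is the axis transformation of \cite[Lemma 4]{ZB}. These identities hold for any state of the two qubits. With $a$ in the state $\ket1$, the circuit $\sqO{Z}{t}\MCO{W}{a}{t}$ applies $R_{\hat x}(\frac\pi4)$ to $t$. Finally, $H\propto SR_{\hat x}(\frac\pi4)^2S$ and $T\propto HR_{\hat x}(\frac\pi4)H$.
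\end{proof}

\section{Arbitrary gate sets}\label{sec:general}

In this section we prove the converse of Lemma~\ref{lem:nec}, with no assumption on $\Gamma$. We show that a non-universal set has a symmetry of a product form, and we then reduce this symmetry until it can be recognized. Reducing a large tensor to small ones is also a central technique in Holant dichotomies, see for example \cite{SC}.

Arrange $mk$ qubits in $m$ rows and $k$ columns. We call an $m$-qubit operator $A$ a \emph{symmetry} of $\Gamma$ if, for each $k$-qubit gate $U\in\Gamma$, applying $A$ to every column commutes with applying $U$ to every row:
\begin{equation}\label{eq:sym}
A^{\otimes k}\,U^{\otimes m}=U^{\otimes m}A^{\otimes k}.
\end{equation}
Multiples of the permutations of the $m$ qubits are symmetries of every gate set, and we call them \emph{trivial}. Products and limits of symmetries are symmetries, while sums in general are not. In Appendix~\ref{apx:sym} we obtain the following lemma by adding a tangent space argument to the method of \cite{Iva}.

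\begin{lemma}\label{lem:exist}
A gate set which is not universal has a nontrivial symmetry on four qubits.
\end{lemma}

It is convenient to work in the Pauli basis $\sigma_0=I$, $\sigma_1=X$, $\sigma_2=Y$, $\sigma_3=Z$. We call a tensor $t$ \emph{invariant} if $\sum t_{\alpha_1\dots\alpha_m}\sigma_{\alpha_1}\otimes\dots\otimes\sigma_{\alpha_m}$ is a symmetry. Conjugation by $U$ acts on the Pauli strings by a real orthogonal matrix $O_U$, and \eqref{eq:sym} states that $O_U^{\otimes m}$ fixes $t^{\otimes k}$. For $m=2$, it states that the matrix $t^{\otimes k}$ commutes with $O_U$. The following operations take invariant tensors to invariant tensors:
\begin{itemize}
\item scaling, tensor products and reordering of indices;
\item \emph{contracting} two indices, by setting them equal and summing;
\item \emph{merging} two indices, by replacing $\sigma_\alpha\otimes\sigma_\beta$ with $\sigma_\alpha\sigma_\beta$.
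\end{itemize}
Indeed, each operation on $k$ qubits is the $k$-th tensor power of the operation on one qubit. Contraction respects $O_U$ because this matrix is orthogonal, and merging does because conjugation respects products.

From now on Latin tensor indices run over $1,2,3$. For a tensor $\tau$ with Latin indices, $1\oplus\tau$ denotes the tensor with $t_{0\dots0}=1$, with $t_{a_1\dots a_m}=\tau_{a_1\dots a_m}$, and with all other entries zero. Contracting $1\oplus\tau$ with $1\oplus\tau'$ gives $1\oplus\tau''$, where $\tau''$ is the corresponding contraction of $\tau$ with $\tau'$. A change of frame rotates all Latin indices by one element of $SO(3)$.

\begin{lemma}\label{lem:marginal}
If $\Gamma$ has a nontrivial symmetry, then it has an invariant tensor $1\oplus\tau$, where $\tau$ is real, nonzero, and has $d\ge1$ indices. If $d=2$, then $\tau$ is not the identity matrix.
\end{lemma}
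\begin{proof}
Write the symmetry as a vector $\ket A=\sum_{x,y}A_{xy}\ket x\ket y$ on $m$ output qubits and $m$ input qubits, and normalize it. By \eqref{eq:sym}, $\ket A^{\otimes k}$ is fixed when $U$ acts on each output row and $\bar U$ on each input row. The same is then true of $\rho^{\otimes k}$, under conjugation, for the reduced state $\rho$ of $\ket A$ on any subset of its qubits. Since $(\bar UB\bar U^\dagger)^T=UB^TU^\dagger$, transposing the input qubits of $\rho$ gives a Hermitian symmetry $\tilde\rho$.

Discard every pair of one output and one input whose reduced state is $(\ket{00}+\ket{11})/\sqrt2$. Such pairs factor out of $\ket A$. They do not exhaust the qubits, since $A$ is not a multiple of a permutation. The remaining qubits are in a pure state, so we can choose among them a smallest subset whose reduced state $\rho$ is not maximally mixed. Let $d$ be its size. All proper marginals of $\rho$ are maximally mixed, so the Pauli tensor of $2^d\tilde\rho$ has the form $1\oplus\tau$ with $\tau$ real and nonzero.

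If $d=2$ and $\tau=I$, then $\tilde\rho=\mathrm{SWAP}/2$. For two outputs or two inputs this gives $\rho=\mathrm{SWAP}/2$, which is not positive. For one output and one input it gives a pair which we have discarded.
\end{proof}

The case of two indices accounts for four of the classes. We prove the next lemma in Appendix~\ref{apx:sym}.

\begin{lemma}\label{lem:two}
If $1\oplus N$ is invariant for a real $3\times3$ matrix $N\notin\{0,I\}$, then in some frame $\Gamma$ lies in $\Mon$, $\Real$, $\Flip$ or $\Mod_p$ for some prime $p$.
\end{lemma}

When no such matrix exists, a larger invariant is so constrained that it has to produce $\sum_\alpha\sigma_\alpha^{\otimes4}$, the known extra symmetry of the Clifford group \cite{ZKGG}.

\begin{lemma}\label{lem:many}
Suppose that $0$ and $I$ are the only real matrices $N$ for which $1\oplus N$ is invariant. If $1\oplus\tau$ is invariant for a real $\tau\neq0$ with at least three indices, then $\Gamma\subseteq\Cliff$ in some frame.
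\end{lemma}
\begin{proof}
We write $\|\cdot\|^2$ for the sum of the squared entries. Any real $\eta\ne0$ with at least two indices, for which $1\oplus\eta$ is invariant, satisfies $\|\eta\|^2=3$. Indeed, contracting two copies over all indices except the first gives a matrix $N$ of trace $\|\eta\|^2$, and this matrix must be $I$.

Contract two copies of $\tau$ over all indices except the first two:
\[
M_{abcd}=\textstyle\sum_{\mathbf e}\tau_{ab\mathbf e}\,\tau_{cd\mathbf e}.
\]
With rows $ab$ and columns $cd$, this is a nonzero positive semidefinite $9\times9$ matrix. Each $1\oplus M^j$ is invariant, so $\tr M^2=\tr M^4=\tr M^6=3$. The eigenvalues of $M$ therefore satisfy $\sum\mu^2(1-\mu^2)^2=0$, and $M$ is a projector of rank three.

Next we show that $M$ is symmetric in every pair of indices. We treat the first pair, since the argument applies to any ordering of the four indices. Define
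\begin{gather*}
D_{cd}=\textstyle\sum_aM_{aacd},\qquad D'_{ab}=\sum_cM_{abcc},\\
L_{ecd}=\textstyle\sum_{a,b}\epsilon_{abe}M_{abcd}.
\end{gather*}
By contraction, $1\oplus D$ and $1\oplus D'$ are invariant, so $D,D'\in\{0,I\}$. Merging the first two indices of $1\oplus M$, using $\sigma_a\sigma_b=\delta_{ab}I+i\sum_e\epsilon_{abe}\sigma_e$, gives an invariant tensor whose only possibly nonzero entries are
\[
t_{000}=1,\qquad t_{0cd}=D_{cd},\qquad t_{ecd}=iL_{ecd}.
\]
Contract two copies of $t$ over their last two indices, with no complex conjugation. The resulting matrix $s$ has the entries
\begin{gather*}
s_{00}=1+\|D\|^2,\qquad s_{ef}=-\textstyle\sum_{c,d}L_{ecd}L_{fcd},\\
s_{0e}=s_{e0}=i\textstyle\sum_{c,d}D_{cd}L_{ecd}.
\end{gather*}
The last of these vanishes, since either $D=0$, or $D=I$ and $\sum_cL_{ecc}=\sum_{a,b}\epsilon_{abe}D'_{ab}=0$. Hence $s/s_{00}=1\oplus N$ with $N$ negative semidefinite. This forces $N=0$ and $L=0$, as required. Full symmetry also gives $\tr D=\sum_{a,c}M_{acac}=3$, and so $D=I$.

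Now regard $M$ as an orthogonal projector on real $3\times3$ matrices. Its image has an orthonormal basis of symmetric matrices $B_1,B_2,B_3$. From
\[
M_{abcd}=M_{acbd}=\textstyle\sum_i(B_i)_{ac}(B_i)_{bd}
\]
we get $M(B)=\sum_iB_iBB_i$, and in particular $\sum_iB_i^2=M(I)=D=I$. Since $M(B_j)=B_j$, the standard computation for the fixed points of a unital channel gives
\[
\textstyle\sum_i\|[B_i,B_j]\|^2=2\tr B_j^2-2\tr\big(B_jM(B_j)\big)=0.
\]
The $B_i$ thus commute, and we can choose a frame in which they are diagonal. In this frame $M$ projects onto the diagonal matrices, so $M_{abcd}$ is $1$ if all indices agree and $0$ otherwise.

The symmetry given by $1\oplus M$ is then $\sum_\alpha\sigma_\alpha^{\otimes4}$. Its $k$-th tensor power is $\sum_QQ^{\otimes4}$, summed over the $k$-qubit Pauli strings. Conjugating by $U^{\otimes4}$ and comparing the coefficients of $Q^{\otimes4}$ gives $\sum_{Q'}(O_U)_{QQ'}^4=1$. The rows of $O_U$ are unit vectors, so each has a single nonzero entry, and $U$ is a Clifford gate.
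\end{proof}

Together, these lemmas give our main result.

\begin{theorem}\label{thm:main}
A set of qubit gates is universal iff there is no frame in which all of its gates lie in one of the classes $\Fix$, $\Mon$, $\Real$, $\Flip$, $\Mod_p$ or $\Cliff$.
\end{theorem}
\begin{proof}
One direction is Lemma~\ref{lem:nec}. If $\Gamma$ is not universal, then Lemmas~\ref{lem:exist} and~\ref{lem:marginal} provide an invariant $1\oplus\tau$ with $d$ indices. For $d=1$, the symmetry is $I+\|\tau\|Z$ in a suitable frame. The largest eigenvalue of its $k$-th tensor power is simple, with eigenvector $\ket0^{\otimes k}$, so $\Gamma\subseteq\Fix$. If some $1\oplus N$ with real $N\notin\{0,I\}$ is invariant, as happens for $d=2$, then Lemma~\ref{lem:two} applies. In the remaining case $d\ge3$ and Lemma~\ref{lem:many} applies.
\end{proof}

The list cannot be shortened, as we show in Appendix~\ref{apx:max}.

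\begin{lemma}\label{lem:max}
No class is contained in a different class, in any frame. The classes of Table~\ref{tab:classes}, taken in all frames, are exactly the maximal non-universal gate sets.
\end{lemma}

The number of qubits which is needed is bounded by earlier work. A finite universal set of gates on at most $k\ge2$ qubits is $n$-universal for $n=256(k-1)+1$ by \cite{Iva}, and already for $n=16(k-1)+1$ by \cite{KFG}.

Theorem~\ref{thm:main} also covers continuous evolution. Obstructions of the following kinds were found for Hamiltonians in \cite{CLMO,BDNB}, and we can now say that there are no others.

\begin{corollary}
For a $k$-qubit Hamiltonian $h$, the set $\{e^{-iht}\}_{t\in\mathbb R}$ is not universal iff, in some frame and after adding a multiple of $I$, one of the following holds: $h$ has the eigenvector $\ket0^{\otimes k}$, it is purely imaginary, it contains only Pauli strings of odd weight, or it commutes with $P(\frac{2\pi}p)^{\otimes k}$ for a prime $p$.
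\end{corollary}
\begin{proof}
A one-parameter group in $\Mon$ is diagonal and one in $\Cliff$ is scalar, so both lie in $\Fix$. Differentiating the conditions for $\Fix$, $\Real$, $\Flip$ and $\Mod_p$ at $t=0$ gives the four cases. In the last case a possible shift by a multiple of $I$ vanishes on taking the trace. The converse follows by exponentiating.
\end{proof}

\section{One Hermitian gate}

Almost every two-qubit gate is universal on its own \cite{DBE,Lloyd}, but the Hermitian gates have measure zero and are not covered by this statement. In fact, no Hermitian two-qubit gate is $2$-universal, since its two placements generate a dihedral group. With more qubits, Theorem~\ref{thm:main} reduces the question to a short calculation. Consider
\[
\Omega(\hat v)=\tfrac1{\sqrt2}\big(I\otimes X+\Pi(\hat v)\otimes Z\big).
\]
The two terms anticommute, so this gate is both Hermitian and unitary. It applies a $\pi$-rotation about $(\hat x\pm\hat z)/\sqrt2$ to the second qubit when the first is in the state $\pm\hat v$. These two axes are perpendicular, so $\Omega(\hat v)$ equals one CNOT up to single-qubit gates.

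\begin{theorem}\label{thm:single}
The Hermitian gate $\Omega(\hat v)$ is universal on its own iff $v_xv_yv_z\neq0$.
\end{theorem}
\begin{proof}
The gate $\Omega=\Omega(\hat v)$ commutes with $X\otimes X$ if $v_x=0$, is real if $v_y=0$, and anticommutes with $Z\otimes Z$ if $v_z=0$. Lemma~\ref{lem:nec} applies in each case. We now assume that $v_xv_yv_z\ne0$ and exclude the six classes.

Suppose that $\Omega$ is in $\Real$, $\Flip$ or $\Mod_p$ in some frame. Then there is an orthogonal $3\times3$ matrix $O\ne I$ (a reflection, $-I$, or a rotation, respectively) which maps $\Omega$ to $s\Omega$, with $s=\pm1$, when it is applied to the Pauli vectors of both qubits. That is,
\[
O\hat x=s\hat x,\qquad O\hat v\otimes O\hat z=s\,\hat v\otimes\hat z.
\]
Thus $\hat x$, $\hat z$ and $\hat v$ are eigenvectors of $O$. The first two make $O$ diagonal, and the third then forces $O=-I$. The two equations give $s=-1$ and $s=1$, a contradiction.

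In the product basis along an axis $\hat r$, the diagonal entries of $\Omega$ are $(\pm r_x\pm(\hat v\cdot\hat r)r_z)/\sqrt2$, with all four choices of signs. An entry of modulus one would require $r_y=0$ and $\hat v=\pm\hat r$, contrary to $v_y\neq0$. This excludes $\Fix$. It also shows that if $\Omega$ is monomial in this basis, then its diagonal vanishes and $r_x=0$. Extending $\Pi$ linearly to all vectors, we have
\begin{multline}\label{eq:conj}
\Omega\,(\Pi(\hat r)\otimes I)\,\Omega\\
=(\hat r\cdot\hat v)\,\Pi(\hat v)\otimes I+\Pi(\hat r\times\hat v)\otimes Y.
\end{multline}
For a monomial gate this operator is diagonal. As $\hat r\times\hat v$ is perpendicular to $\hat r$, it must vanish, and then $v_x=\pm r_x=0$. This excludes $\Mon$.

If $\Omega$ is Clifford in some frame, then \eqref{eq:conj} is a single Pauli string of that frame for each of its three axes $\hat r$. An axis with $\hat r\cdot\hat v\ne0$ must then be $\pm\hat v$, and taking another axis for $\hat r$ shows that $\hat y$ also lies along an axis of the frame. Hence $v_y\in\{0,\pm1\}$, which is impossible.
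\end{proof}

The Hermitian sets are compared in Table~\ref{tab:sets}.

\begin{table}[h]
\centering
\resizebox{0.99\linewidth}{!}{
\begin{tabular}{|c||c|c|}
\hline
Hermitian set & Gates & Source\\
\hline
$\{CNOT,H,\Pi_T\}$ & 3 & \cite{ZB}\\
$\{CNOT,\Pi(\hat v)\}$ & 2 & Corollary~\ref{cor:axis}\\
$\{\Omega(\hat v)\}$ & 1 & Theorem~\ref{thm:single}\\
\hline
\end{tabular}}
\caption{Universal Hermitian sets, with $v_xv_yv_z\neq0$. The second is universal on two qubits. For the third, $17$ qubits suffice by \cite{KFG}.}
\label{tab:sets}
\end{table}

\section{Conclusion}

We have shown that the CNOT needs only one fixed $\pi$ pulse for universal quantum computation, and that its axis can be anywhere off the three coordinate planes. We then found all maximal non-universal sets of qubit gates. They form six families, and checking them suffices to show that a single Hermitian two-qubit gate can be universal.

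Our classification concerns the approximation of all unitaries when gates can be placed on any qubits. A set inside one of the classes may still perform every computation on encoded states, as the Toffoli and Hadamard gates do \cite{Shi}. We have not described the smaller classes which lie inside the six maximal ones, or their computational power. It also remains to find the least number of qubits on which $\Omega(\hat v)$ is universal, and to extend Theorem~\ref{thm:main} to qudits, where Lemmas~\ref{lem:two} and~\ref{lem:many} would need to be replaced.

\appendix
\section*{Appendix}

\section{Proof of the two-qubit Lemma}\label{apx:two}

\begin{proof}[Proof of Lemma~\ref{lem:primitive}]
The two CNOT gates generate all permutations of $\ket{01},\ket{10},\ket{11}$. They act trivially on the span of $\ket{00}$ and $\ket{++}$, and irreducibly on its orthogonal complement. Any matrix which commutes with both therefore has the form
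\begin{equation}\label{eq:B}
B=\alpha\,I\otimes I+\sum_{a,b\in\{0,+\}}\beta_{ab}\,E_{ab}\otimes E_{ab},
\end{equation}
where the four matrices $E_{ab}=\ket a\bra b$ are a basis of the space $M_2$ of $2\times2$ matrices. We will use the following fact.

\smallskip
$(*)$ \emph{If $B$ in \eqref{eq:B} is invertible and lies in $\mathcal W\otimes M_2$ for a subspace $\mathcal W$ of dimension at most two, then $I\in\mathcal W$.}
\smallskip

The sum in \eqref{eq:B} has rank at most two, so $\alpha\ne0$. In the expansion
\[
I=2E_{00}+2E_{++}-\sqrt2E_{0+}-\sqrt2E_{+0}
\]
all four coefficients $\gamma_{ab}$ are nonzero, so $I$ and any three of the $E_{ab}$ are linearly independent. Expanding the second factor of $B$ in the basis $E_{ab}$ shows that each $\alpha\gamma_{ab}I+\beta_{ab}E_{ab}$ is in $\mathcal W$. If no $\beta_{ab}$ vanished, three of these would be independent. One of them therefore vanishes, which proves $(*)$.

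(a) If $B$ commutes with $G_2$, it has the form \eqref{eq:B}, and each $\beta_{ab}E_{ab}$ commutes with every $u\in\Gamma_1$. A nonzero $\beta_{ab}$ would make $\ket0$ or $\ket+$ a common eigenvector of $\Gamma_1$, and $K$ would preserve the $z$ or the $x$ axis. Hence $B$ is scalar.

(b) Suppose that $B\neq0$ and $V^TBV=\chi(V)B$ for all $V\in G_2$. The kernel of $B$ is invariant, so $B$ is invertible by (a). A CNOT gate $C$ is symmetric and is its own inverse, so $B^{-1}CB=\chi(C)C$. Since $\tr C=2$, we get $\chi(C)=1$, and $B$ has the form \eqref{eq:B}. Choose $u\in\Gamma_1$ which does not preserve the $y$ axis, and let $\mu_1\ne\mu_2$ be its eigenvalues. The map $w\mapsto u^Twu$ on $M_2$ has the eigenvalues $\mu_1^2,\mu_2^2,\mu_1\mu_2,\mu_1\mu_2$, so its eigenspaces have dimension at most two. We have $B\in\mathcal W\otimes M_2$ for the eigenspace $\mathcal W$ with eigenvalue $\chi(u\otimes I)$. By $(*)$, $u^Tu\propto I$. Then $\bar u\propto u$, contrary to the choice of $u$.

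(c) Let $B$ be the difference of the projectors onto the two planes, so that $VBV^\dagger=\chi(V)B$ with $\chi(V)=\pm1$. As in (b), $\chi(C)=1$ and $B$ has the form \eqref{eq:B}. For a non-scalar $u\in\Gamma_1$, the eigenspaces of $w\mapsto uwu^\dagger$ have dimension at most two, and $(*)$ gives $\chi(u\otimes I)=1$. Thus $B$ commutes with all generators of $G_2$, contrary to (a).

(d) A reflection which permutes four orthogonal lines either fixes them all, and then its root lies on one of them, or exchanges two, and then its root is an equal-weight superposition of these two. Two such roots have squared overlap $0$, $\frac14$, $\frac12$ or $1$, unless both are superpositions of the same two lines. Take $\ket r$ from Lemma~\ref{lem:infinite}. Neither value in \eqref{eq:overlap} is on this list, so $\ket r$, $\ket{r_2}$ and $\ket{r_3}$ lie in one plane, which also contains $\ket{r_1}$. This plane is not $\mathbb C^2\otimes\ket-$, since it contains $\ket{r_2}$, and so it meets $\mathbb C^2\otimes\ket-$ in a single line. Therefore $\ket r\propto\ket{r_1}$, which gives $g\hat z=\hat z$ and $c=0$, a contradiction.
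\end{proof}

\section{Proofs of symmetry Lemmas}\label{apx:sym}

We use the following consequence of \cite[Theorem 1.4]{GT}, which is stated for unitary groups in \cite[Section 2]{Iva}.

\smallskip\noindent\textbf{Fact.} \emph{Let $G$ be a closed subgroup of $U(q)$, with $q\ge5$, which contains the global phases. If the space of operators commuting with $V^{\otimes4}$ for all $V\in G$ has dimension $24$, then $G=U(q)$.}
\smallskip

The passage to a Hilbert function in the next proof is due to Ivanyos \cite{Iva}, and we repeat it for completeness.

\begin{proof}[Proof of Lemma~\ref{lem:exist}]
We assume that all four-qubit symmetries are trivial and show that $\Gamma$ is universal. Let $G_n'$ be generated by $G_n$ and the permutations of the $n$ qubits. The permutations normalize $G_n$, so $G_n$ is a closed subgroup of finite index in $G_n'$. Since $U(2^n)$ is connected, it suffices to show that $G_n'=U(2^n)$ for some $n\geq 3$.

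Let $\mathcal V$ be the space of four-qubit operators. The operators on four copies of an $n$-qubit register form the space $\mathcal V^{\otimes n}$, with one factor for each column. For a $k$-qubit gate $U\in\Gamma$, define a linear map on $\mathcal V^{\otimes k}$ by
\[
\Delta_U(B)=U^{\otimes4}B(U^\dagger)^{\otimes4}-B.
\]
The operators which commute with $V^{\otimes4}$ for all $V\in G_n'$ are the symmetric tensors in $\mathcal V^{\otimes n}$ which are annihilated by $\Delta_U\otimes\mathrm{id}$ for every $U\in\Gamma$ with $k\le n$.

Let $J$ be the homogeneous ideal in the polynomial ring $\mathbb C[\mathcal V]$ generated by the coordinates of the maps $A\mapsto\Delta_U(A^{\otimes k})$. Polynomials of degree $n$ are the linear functionals on symmetric tensors. The degree $n$ part $J_n$ is spanned by the functionals $(\phi\circ\Delta_U)\otimes\psi$, with $\phi$ and $\psi$ arbitrary linear functionals. The dimension of the commutant is therefore the Hilbert function $\dim(\mathbb C[\mathcal V]_n/J_n)$.

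The zeros of $J$ are the four-qubit symmetries. By assumption, the projective scheme defined by $J$ is supported on $24$ distinct points, given by the permutations $\kappa$ of four qubits. We show that it is reduced. Suppose that the differentials of all generators at $\kappa$ annihilate a vector $\kappa E\in\mathcal V$. This means that $\kappa^{\otimes k}\sum_{j=1}^kE_j$ commutes with $U^{\otimes4}$ for each $U\in\Gamma$, where $E_j$ denotes $E$ acting on column $j$. As $\kappa^{\otimes k}$ commutes with $U^{\otimes4}$, so does $\sum_jE_j$, and so does
\[
\exp\Big(s\textstyle\sum_jE_j\Big)=\big(e^{sE}\big)^{\otimes k}.
\]
Hence $e^{sE}$ is a symmetry for every real $s$. For small $s$ it is close to $I$, and being trivial it must be a multiple of $I$. Thus $E$ is scalar.

The projective scheme therefore has a zero tangent space at each of its $24$ points, and by Nakayama's lemma each local ring is $\mathbb C$. The Hilbert function of $24$ reduced points equals $24$ for all large $n$. The Fact now gives $G_n'=U(2^n)$.
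\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:two}]
Transposes, products and limits of invariant matrices are invariant. If $t$ is an invariant matrix, then conjugation by $U$ preserves each eigenspace of $t^{\otimes k}$. We also use the fact that a unitary which preserves the algebra of diagonal matrices under conjugation is monomial.

\emph{Case 1: $N$ is orthogonal.} If $\det N=1$, choose a frame in which $N$ is a rotation about $\hat z$. The closure of the group which it generates contains a rotation by $2\pi/p$ for some prime $p$. Conjugation by $U$ then commutes with conjugation by $P(\frac{2\pi}p)^{\otimes k}$, so $\Gamma\subseteq\Mod_p$. If $\det N=-1$ and $N^2\ne I$, we apply this argument to $N^2$.

Otherwise, in a suitable frame, $N$ is $\mathrm{diag}(1,-1,1)$ or $-I$. In the first case $(1\oplus N)^{\otimes k}$ is the map $B\mapsto B^T$. It commutes with conjugation by $U$ iff $\bar UB^T\bar U^\dagger=UB^TU^\dagger$ for all $B$, so $\Gamma\subseteq\Real$. In the second case the map is $B\mapsto Y^{\otimes k}B^TY^{\otimes k}$, and in the same way $\Gamma\subseteq\Flip$.

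If $N$ is not orthogonal, let $\lambda>0$ be the largest eigenvalue of $N^TN$. Choose a frame in which $N^TN$ is diagonal and this eigenvalue belongs to the set of Pauli operators $\mathcal E=\{Z\}$, $\{X,Y\}$ or $\{X,Y,Z\}$.

\emph{Case 2: $\lambda<1$.} The eigenspace of $(1\oplus N^TN)^{\otimes k}$ with eigenvalue $\lambda$ is spanned by the operators of $\mathcal E$ acting on single qubits, since Pauli strings of higher weight have eigenvalues at most $\lambda^2$. For $\mathcal E=\{Z\}$, these operators generate the diagonal algebra, and $\Gamma\subseteq\Mon$. Otherwise, multiplied by $i$, they generate the Lie algebra $\mathfrak{su}(2)^{\oplus k}$. Conjugation by $U$ permutes its simple summands and acts on each by a rotation. Thus $U$ is a product of single-qubit gates and a qubit permutation, and $\Gamma\subseteq\Flip$.

\emph{Case 3: $\lambda\ge1$ and $N$ is not orthogonal.} The powers of $(1\oplus N^TN)/\lambda$ converge to the projector onto the span of a set $\mathcal F$, where $\mathcal F=\mathcal E$ if $\lambda>1$ and $\mathcal F=\mathcal E\cup\{I\}$ if $\lambda=1$. The corresponding symmetry is $A=\sum_{\sigma\in\mathcal F}\sigma\otimes\sigma$, and its square as a two-qubit operator is also a symmetry. Since $N$ is not orthogonal, there are five possibilities. We omit the tensor signs.
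\begin{itemize}
\item $\mathcal F=\{Z\}$. Then $UZ^{\otimes k}U^\dagger=\pm Z^{\otimes k}$, and $\Gamma\subseteq\Mod_2$.
\item $\mathcal F=\{I,Z\}$. Then the diagonal algebra is preserved, and $\Gamma\subseteq\Mon$.
\item $\mathcal F=\{X,Y\}$. Then $A^2=2(II-ZZ)$. Squaring the matrix $1\oplus\mathrm{diag}(0,0,-1)$ gives the previous item.
\item $\mathcal F=\{I,X,Y\}$. Then $A^2=3II+2(XX+YY-ZZ)$.
\item $\mathcal F=\{X,Y,Z\}$. Then $A^2=3II-2(XX+YY+ZZ)$.
\end{itemize}
In the last two items, the Pauli tensor of $A^2/3$ is $1\oplus N'$ with $N'^TN'=\frac49I$, and Case 2 applies.
\end{proof}

\section{Maximality of the classes}\label{apx:max}

\begin{proof}[Proof of Lemma~\ref{lem:max}]
The single-qubit gates of $\Flip$ are all of $U(2)$. Those of $\Cliff$ give a finite group of rotations which preserves no axis. Those of each other class preserve one axis and include all rotations about it. In addition, CZ lies in every class except $\Flip$. These facts exclude all inclusions which involve $\Flip$ or $\Cliff$.

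For an inclusion among the other classes, the preserved axes must coincide, and we take them to be the $z$ axis. Then $\Mon$ and $\Mod_p$ keep their form, $\Fix$ refers to either $\ket0^{\otimes k}$ or $\ket1^{\otimes k}$, and the condition for $\Real$ becomes $X^{\otimes k}\bar UX^{\otimes k}\propto U$. The following gates separate every ordered pair, where by symmetry we take a class $\Fix$ which is to be contained in another to refer to $\ket0^{\otimes k}$.
\begin{itemize}
\item CZ is in $\Fix$, $\Mon$ and $\Mod_p$, but not in $\Real$.
\item CNOT is in $\Fix$ and $\Mon$, but not in $\Mod_p$.
\item $\sqrt{\mathrm{SWAP}}$ is in $\Fix$ and $\Mod_p$, but not in $\Mon$.
\item $e^{i\pi Z\otimes X/4}$ is in $\Real$, but not in $\Fix$, $\Mon$ or $\Mod_p$.
\item The gate which exchanges $\ket0^{\otimes p}$ with $\ket1^{\otimes p}$ and fixes the other basis states is in $\Mon$ and $\Mod_p$, but not in $\Fix$, or in $\Mod_{p'}$ for a prime $p'\neq p$.
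\end{itemize}
By Theorem~\ref{thm:main}, a non-universal set which contains a class lies in some class, and by the above this is the same class in a possibly different frame. On each number of qubits the two are conjugate compact Lie groups, one inside the other, and hence equal. Each class is therefore maximal, and Theorem~\ref{thm:main} shows that there are no other maximal sets.
\end{proof}

\end{document}
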